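\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Parametrized Abel--Jacobi maps\\ and points of low degree on the generic Jacobian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Ut}{\widetilde{U}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Jac}{Jac}
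\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Imag}{Im}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\begin{document}
\maketitle

\begin{abstract}
Let $J$ be the Jacobian of the generic complex curve of genus $g\geq 3$, an abelian variety over the function field $k$ of $\M_g$. The strong form of Franchetta's conjecture, proved by Mestrano and Kouvidakis, implies that $J(k)=0$. Farkas and Pirola have conjectured that for $g\geq 5$ the universal Kummer variety has no nonzero rational section; equivalently, $J$ acquires no new points over any quadratic extension of $k$.

We prove this conjecture together with its analogue in every degree: if $F/k$ is any extension of degree $d$ and $g\geq 3d-1$, then $J(F)=0$, and every $F$-point of the Picard scheme is a multiple of the canonical class. The bound is sharp for $d=2$ and has the correct order of growth in $d$. The proof attaches to a point of degree $d$ a twisted cohomology class of the mapping class group whose $d$th power vanishes. We then evaluate this power on an abelian cycle of nested bounding pair maps.
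\end{abstract}

\section{Introduction}

Let $g\geq 3$, let $\M_g$ be the moduli space of smooth complex curves of genus $g$, and let $k=\C(\M_g)$. The \emph{generic curve} of genus $g$ is defined over $k$. We write $\Pic$ for its Picard scheme, $J=\Pic^0$ for its Jacobian, and $K$ for its canonical class. A point of $J$ over an extension $F/k$ of degree $d$ is an algebraic rule assigning an unordered $d$-tuple of points of $\Jac(C)$ to a general curve $C$.

\para{Franchetta's problem}
Franchetta conjectured that $K$ generates the Picard group of the generic curve. Arbarello--Cornalba \cite{AC} deduced this from Harer's computation \cite{Har} of the second homology of the mapping class group $\Mod_g$. Mestrano \cite{Me} and Kouvidakis \cite{Ko} proved the stronger statement
\begin{equation}\label{eq:franchetta}
\Pic(k)=\Z\cdot K,\qquad\text{and in particular}\qquad J(k)=0.
\end{equation}
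Hain \cite{Hai} showed that $J(F)$ is finite when $F$ is the function field of the moduli space of curves with a level structure. Such extensions are unramified over the stack $\M_g$, so they are governed by subgroups of $\Mod_g$. An arbitrary extension is branched along a divisor about which nothing is known in advance.

Branched extensions of small degree can carry new points. A general curve of genus $4$ has two trigonal pencils, and their difference is a nonzero point of $J$ over a quadratic extension. Voisin \cite{Vo}, following work of Xue \cite{Xu}, recently proved that every quadratic point in genus $4$ is a multiple of this one. Her paper records the following conjecture. Here $\cJ\to\M_g$ is the universal Jacobian.

\begin{conjecture}[Farkas--Pirola]\label{conj:FP}
For $g\geq 5$, the Kummer fibration $\cJ/\{\pm1\}\to\M_g$ has no rational section other than the zero section.
\end{conjecture}

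To our knowledge no case of this conjecture was known, nor any corresponding statement for arbitrary extensions of higher degree. Our main result treats all degrees at once.

\begin{theorem}\label{thm:main}
Let $d\geq 2$ and $g\geq 3d-1$. For every field extension $F/k$ of degree $d$ we have $\Pic(F)=\Z\cdot K$. In particular $J(F)=0$.
\end{theorem}

A rational section of the Kummer fibration is a Galois-stable set $\{\pm x\}$ of points of $J$, and then $x$ is defined over an extension of degree at most $2$. The case $d=2$ therefore gives the following.

\begin{corollary}
Conjecture~\ref{conj:FP} is true.
\end{corollary}

In the other direction, a holomorphic differential on the generic curve has a zero $z$ of degree at most $2g-2$ over $k$. The point $(2g-2)z-K$ of $J$ is nonzero, since curves carrying a differential with a single zero depend on only $2g-1$ parameters. So the linear growth in Theorem~\ref{thm:main} is correct.

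\begin{corollary}\label{cor:linear}
The least degree $d(g)$ of a nonzero closed point of $J$ satisfies
\[\frac{g+1}{3}<d(g)\leq 2g-2.\]
\end{corollary}

\para{Remark}
The example in genus $4$ shows that Theorem~\ref{thm:main} is sharp for $d=2$. We do not expect it to be sharp for large $d$, and we do not know whether $d(g)=2g-2$ for all large $g$.

\para{Parametrized Abel--Jacobi maps}
Our method comes from the paper of Church--Farb \cite{CF} on Johnson's invariants of the Torelli group. They evaluate the Abel--Jacobi map of a family of surfaces over a torus of commuting bounding pair maps. The calculation can be done piece by piece: as a bounding pair map is traversed, the image of a point on the far side of the pair travels once around a known circle in the Jacobian.

Let $H$ be the local system $H_1(C,\Q)$ on $\M_g$. A point $x\in J(F)$ has conjugates $x_1,\dots,x_d$, each of which has a class $\nu(x_i)$ in the first cohomology of a branched cover of $\M_g$, with coefficients in $H$. The sum of the squares of these classes descends to $\M_g$, where it lies in a space spanned by two tautological classes. Because the $\nu(x_i)$ anticommute and sum to zero, a suitable $d$th power of this sum vanishes. On the other hand, a calculation in the manner of \cite{CF}, with $2d$ nested bounding pairs, shows that the $d$th power of the main tautological class is nonzero.

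The idea of squaring a quadratic point, to obtain a cycle defined over $k$, is due to Voisin \cite{Vo}. She studies the square in genus $4$ at the generic point of $\M_4$, using infinitesimal invariants and an Ax--Schanuel theorem. We work instead with cohomology classes on all of $\M_g$. Abelian cycles have also been used, by Li--Litt--Salter--Srinivasan \cite{LLSS}, to obstruct rational points on generic curves.

\para{Indeterminacy}
To work on all of $\M_g$ we need to know that a rational $d$-valued section is regular away from a locus of large codimension. Over a point of indeterminacy, the Jacobian contains a curve of gonality at most $d$. Our second result bounds how often this can happen.

\begin{theorem}\label{thm:codim}
Let $d\geq 2$, and let $Y\subset\M_g$ be an irreducible closed subvariety. Suppose that for general $C\in Y$ there is a nonconstant map to $\Jac(C)$ from a smooth projective curve of gonality at most $d$. Then either the curves in $Y$ themselves have gonality at most $d$, or $\codim Y\geq g-d$. In both cases
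\[\codim Y\geq g-2d+2.\]
\end{theorem}

The last bound is attained by the $d$-gonal locus when $g\geq 2d-2$. For $d=2$ it is essentially a theorem of Naranjo--Pirola \cite{NP}. They work with subvarieties of $\mathcal{A}_g$, and they ask what happens in higher gonality. Our proof, like theirs, uses the adjoint forms of Collino--Pirola \cite{CP}.

\para{Outline of paper}
In \S\ref{sec:setup} we introduce the two tautological classes and compute their simplest products. In \S\ref{sec:abelian} we evaluate their powers on abelian cycles. Section~\ref{sec:gonality} contains the proof of Theorem~\ref{thm:codim}, and is independent of the two sections before it. We prove Theorem~\ref{thm:main} in \S\ref{sec:proof}. The case $(d,g)=(2,5)$ is too small for the abelian cycle, and is settled there by a calculation with intersection numbers.

\section{Setup and first computations}\label{sec:setup}

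Cohomology has rational coefficients unless a coefficient sheaf is indicated. We regard $\M_g$ as a stack, so that its cohomology with local coefficients is that of $\Mod_g$. Put $\eps=2g-2$.

For a family of curves $\cC_B\to B$, let $K\in H^2(\cC_B)$ be the relative canonical class, and let $\cC_B^n$ be the $n$th fiber power. Subscripts denote pullback from the indicated factors, and $\Delta$ is the class of the diagonal in $\cC_B^2$. We write $\int$ for pushforward to $B$, and $\int_i$ for pushforward along the $i$th factor. Thus $\kappa_i=\int K^{i+1}$.

\para{Sections of the Jacobian}
The bundle of Jacobians over $B$ is the torus bundle $H_\R/H_\Z$. A continuous section $x$ lifts locally to $H_\R$, and the differences of the local lifts form a cocycle. We denote its class by
\[\nu(x)\in H^1(B;H).\]
This class is additive in $x$ and compatible with base change. Over the base $\cC_B$ we have the \emph{parametrized Abel--Jacobi map}, the section $z\mapsto \eps z-K$. Dividing its class by $\eps$ gives Morita's class $m\in H^1(\cC_B;H)$; see \cite{Mo}.

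\para{Classes on fiber powers}
We recall the standard translation between twisted cohomology and the cohomology of $\cC_B^n$; see for example \cite{PTY}. Let
\[\delta=\Delta-\frac{K_1+K_2}{\eps}+\frac{\kappa_1}{\eps^2}\ \in H^2(\cC_B^2).\]
Direct substitution gives
\begin{equation}\label{eq:delta}
\int_2\delta_{12}=0,\qquad \int_2K_2\,\delta_{12}=0,\qquad \int_2\delta_{12}\,\delta_{23}=\delta_{13}.
\end{equation}
So $\delta$, viewed as a correspondence, is an $H^*(B)$-linear projector $\delta_*$ on $H^*(\cC_B)$ that kills $1$ and $K$. Its image is the Leray summand $H^{*-1}(B;H)$.

Suppose that $B$ is a variety and that $x$ is an algebraic section. Pulling back the Poincar\'e bundle by the Abel--Jacobi map shows that $\eps x$ is represented by a line bundle $L$ on $\cC_B$. We set
\[D(x)=\frac1\eps\,\delta_*c_1(L)\in H^2(\cC_B).\]
This class is additive in $x$, differs from $c_1(L)/\eps$ by a class pulled back from $B$, and is algebraic when $B$ is smooth. Up to a universal sign, it corresponds to $\nu(x)$ in the Leray decomposition. In the same way $\delta$, as a class on a family of curves over the base $\cC_B$, corresponds to $m$.

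A class in $H^4(\cC_B^2)$ that is fixed by $\delta_*$ in each factor corresponds to a class in $H^2(B;H\otimes H)$, which we call its \emph{symbol}. We choose the sign so that $D(x)_1D(x)_2$ has symbol $\nu(x)\cup\nu(x)$. There are two universal examples. The class $\kappa_1\delta$ has symbol $\kappa_1\theta$, where $\theta\in H\otimes H$ is the symplectic form with a suitable sign. The class
\[\Phi=\int_3K_3\,\delta_{13}\,\delta_{23}\qquad\text{has symbol}\qquad \varphi=\int K\cdot m\cup m.\]
On a single curve, $\Phi$ is a multiple of the Faber--Pandharipande cycle studied in \cite{GG}.

\para{Algebraic classes}
We use the theorem of Canning--Larson--Payne \cite{CLP} that $H^4(\Mbar_{g,n})$ is spanned by tautological classes for all $g$ and $n$.

\begin{proposition}\label{prop:taut}
Let $U\subset\M_g$ be a nonempty Zariski open subset. If $\Psi\in H^4(\cC_U^2)$ is algebraic and is fixed by $\delta_*$ in each factor, then $\Psi=a\Phi+b\kappa_1\delta$ for some $a,b\in\Q$.
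\end{proposition}

\begin{proof}
The space $\cC_U^2$ is open in $\Mbar_{g,2}$. Taking closures of cycles, we extend $\Psi$ to a class on $\Mbar_{g,2}$, which is tautological by \cite{CLP}. Hence $\Psi$ is a polynomial in $K_1,K_2,\Delta,\kappa_1,\kappa_2$. Since $\Delta K_1=\Delta K_2=-\Delta^2$, it is a linear combination of
\[\Delta K_1,\quad \kappa_1\Delta,\quad K_1^2,\quad K_2^2,\quad K_1K_2,\quad \kappa_1K_1,\quad\kappa_1K_2,\quad\kappa_1^2,\quad\kappa_2.\]
Apply $\delta_*$ in both factors. The first two classes become $\Phi$ and $\kappa_1\delta$, and the others become zero.
\end{proof}

\para{Computing products}
The next formulas will be needed only in genus $5$.

\begin{proposition}\label{prop:products}
In $H^*(\M_g)$ we have
\begin{gather*}
\int\delta^2=\int\Delta\delta=-2g,\qquad \int\delta\Phi=\int\Delta\Phi=-\Big(1+\frac1\eps\Big)\kappa_1,\\
\int\Phi^2=-\Big(1+\frac2\eps\Big)\kappa_2+\frac{\kappa_1^2}{\eps^2}.
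\end{gather*}
\end{proposition}

\begin{proof}
The restriction of $\delta$ to the diagonal is $-(1+2/\eps)K+\kappa_1/\eps^2$. By \eqref{eq:delta}, the first two pairs of integrals are obtained by integrating this class against $1$ and against $K$, respectively.

Again by \eqref{eq:delta}, we have $\int\Phi^2=\int K_1K_2\,\delta^2$. Write $\delta=\Delta+r$. The three terms $\Delta^2$, $2\Delta r$ and $r^2$ contribute
\[-\kappa_2,\qquad -\frac{4\kappa_2}{\eps}+\frac{2\kappa_1^2}{\eps^2},\qquad \frac{2\kappa_2}{\eps}-\frac{\kappa_1^2}{\eps^2}.\qedhere\]
\end{proof}

We also need Faber's intersection numbers. For a polynomial $\alpha$ of degree $g-2$ in the $\kappa_i$, put $\langle\alpha\rangle=\int_{\Mbar_g}\alpha\lambda_g\lambda_{g-1}$. By Deligne's theory of weights, a class on $\Mbar_g$ that vanishes on $\M_g$ is a sum of Gysin images from the normalized boundary divisors. The class $\lambda_g\lambda_{g-1}$ vanishes on these divisors, so $\langle\alpha\rangle$ depends only on the class of $\alpha$ in $H^{2g-4}(\M_g)$. By \cite{Fa} and \cite{LX}, we have $\langle\kappa_{g-2}\rangle\neq0$ and
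\[\langle\kappa_1^{g-2}\rangle=\frac{2^{2g-5}\,((g-2)!)^2}{g-1}\,\langle\kappa_{g-2}\rangle.\]
In particular
\begin{equation}\label{eq:kappa}
\kappa_1^d\neq0\ \text{ in } H^{2d}(\M_g)\qquad\text{for } d\leq g-2.
\end{equation}
In genus $5$ the values are
\begin{equation}\label{eq:faber5}
\langle\kappa_1^3\rangle=288\,\langle\kappa_3\rangle,\qquad\langle\kappa_1\kappa_2\rangle=20\,\langle\kappa_3\rangle.
\end{equation}

\section{Abelian cycles}\label{sec:abelian}

We regard $H\otimes H$ as a subspace of the polynomial algebra $\Sym H\otimes\Sym H$. Powers of a class in $H^2(B;H\otimes H)$ will always be taken in the graded-commutative ring $H^*(B;\Sym H\otimes\Sym H)$. This section is devoted to the following statement.

\begin{theorem}\label{thm:power}
Let $d\geq1$ and $g\geq 2d+2$, and let $a,b\in\Q$. If
\[(a\varphi+b\kappa_1\theta)^d=0\quad\text{in}\quad H^{2d}(\M_g;\Sym^dH\otimes\Sym^dH),\]
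then $a=b=0$.
\end{theorem}

\para{Nested bounding pairs}
Put $n=2d$. Build a closed surface $S$ of genus $g$ from a chain of pieces $S_0,\dots,S_n$, as follows. The end pieces $S_0$ and $S_n$ have two boundary components each, and have genus $1$ and $g-n-1\geq 1$. The other pieces are four-holed spheres. For $1\leq i\leq n$, join $S_{i-1}$ to $S_i$ by two annuli, with core curves $\alpha_i$ and $\beta_i$.

The bounding pair maps $f_i=T_{\alpha_i}T_{\beta_i}^{-1}$ are supported in these annuli. They commute and act trivially on $H$, and they form a truly nested collection in the terminology of \cite{CF}. The homology classes $c_i$ of the $\alpha_i$ are linearly independent.

Let $E=(S\times\R^n)/\Z^n\to T^n$ be the surface bundle with monodromy $f_1,\dots,f_n$, and give its fibers complex structures. Let $t_1,\dots,t_n$ be the standard basis of $H^1(T^n)$. Put
\[e_j=-\chi(S_j)>0,\qquad \ell_i=e_0+\dots+e_{i-1},\]
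so that $0<\ell_1<\dots<\ell_n<\eps$. Finally, let
\[G(y,y')=\frac{\min(y,y')\,\big(\eps-\max(y,y')\big)}{\eps}\]
be the Green's function of the interval $[0,\eps]$.

\begin{proposition}\label{prop:torus}
For suitable orientations of the $\alpha_i$, the bundle $E\to T^n$ has $\kappa_1=0$ and
\[\varphi=\sum_{i,i'=1}^nG(\ell_i,\ell_{i'})\;t_it_{i'}\;c_i\otimes c_{i'}.\]
\end{proposition}

\begin{proof}
A point of $S_j$ is fixed by all the $f_i$, so it defines a section $s_j\colon T^n\to E$. The homotopy class of $s_j$ does not depend on the point.

The rotation vector field on each annulus is invariant under the Dehn twist. Extend these fields to a vector field on $S$ with nondegenerate zeros. The indices of the zeros in $S_j$ sum to $\chi(S_j)$. The field is invariant under every $f_i$, so it defines a section of the vertical tangent bundle of $E$, whose Euler class is $-K$. It follows that
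\begin{equation}\label{eq:localize}
\int K\cdot\xi=\sum_{j=0}^ne_j\,s_j^*\xi
\end{equation}
for every cohomology class $\xi$ on $E$. The vertical tangent bundle is trivial along $s_j$, so taking $\xi=K$ gives $\kappa_1=0$.

Now put $m_j=s_j^*m\in H^1(T^n;H)$. Then $m_j-m_{j-1}=\nu(s_j-s_{j-1})$. The section $s_j-s_{j-1}$ of the Jacobian is given by integration along a path $\gamma$ from $S_{j-1}$ to $S_j$. We may take $\gamma$ to cross the annulus around $\alpha_j$ once and to avoid the other annuli. Traversing the $i$th circle of $T^n$ replaces $\gamma$ by $f_i^{\pm1}(\gamma)$. This changes nothing if $i\neq j$, and adds the period $\pm c_j$ if $i=j$. Orienting $\alpha_j$ suitably, we get
\[m_j-m_{j-1}=t_jc_j.\]
The second identity in \eqref{eq:delta} says that $\int K\cdot m=0$, so $\sum e_jm_j=0$ by \eqref{eq:localize}. Put $R_i=\eps-\ell_i=\sum_{j\geq i}e_j$. Solving for $m_j$ gives
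\[m_j=\sum_{i=1}^n\Big(\mathbf{1}_{i\leq j}-\frac{R_i}{\eps}\Big)t_ic_i.\]
By \eqref{eq:localize} we have $\varphi=\sum_je_j\,m_j\cup m_j$. For $i\leq i'$, the coefficient of $t_it_{i'}\,c_i\otimes c_{i'}$ in this sum is
\[R_{i'}-\frac{R_iR_{i'}}{\eps}=\frac{\ell_i(\eps-\ell_{i'})}{\eps},\]
and the case $i\geq i'$ is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:power}]
Restrict to $T^n$, where $H$ is constant. Choose linear forms $u,v$ on $H$ such that $(u(c_i),v(c_i))$ equals $(1,0)$ for odd $i$ and $(0,1)$ for even $i$. They define an algebra homomorphism $\Sym H\otimes\Sym H\to\Q$. By Proposition~\ref{prop:torus}, it carries $a\varphi+b\kappa_1\theta$ to
\[a\sum_{r,s=1}^dG(\ell_{2r-1},\ell_{2s})\,t_{2r-1}t_{2s}.\]
The $d$th power of this class is
\[\pm\, d!\,a^d\,\det\big(G(\ell_{2r-1},\ell_{2s})\big)_{r,s}\;t_1\cdots t_n.\]

The determinant is nonzero. This is a classical property of Green's matrices, but here is a direct argument. Suppose that the function $y\mapsto\sum_r\mu_rG(\ell_{2r-1},y)$ vanishes at $\ell_2,\ell_4,\dots,\ell_n$. This function is continuous and piecewise affine, and it vanishes at $0$ and at $\eps$. Its slope changes only at the points $\ell_{2r-1}$, where it drops by $\mu_r$. On the last interval $[\ell_{n-1},\eps]$ it has the two zeros $\ell_n$ and $\eps$, so it vanishes there. It then has two zeros on the preceding interval, and so on down to $[0,\ell_1]$. Hence it vanishes identically, and every $\mu_r$ is $0$.

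We conclude that $a=0$, so that $b^d\kappa_1^d\theta^d=0$ on $\M_g$. The vector $\theta^d$ is nonzero and invariant. Since $\Sym^dH\otimes\Sym^dH$ is a semisimple local system, $\theta^d$ spans a trivial direct summand. Thus $b^d\kappa_1^d=0$ in $H^{2d}(\M_g)$, and $b=0$ by \eqref{eq:kappa}.
\end{proof}

\section{Curves of small gonality in Jacobians}\label{sec:gonality}

In this section we prove Theorem~\ref{thm:codim}. As in \S\ref{sec:abelian}, the argument rests on how a lift of a map to the Jacobian changes by periods. This time we follow the change to first order in the moduli of the curve. We begin with the linear algebra.

\begin{lemma}\label{lem:scalar}
Let $C$ be a curve of genus $g$ and gonality greater than $d$, and let $V=H^0(C,K_C)$. Let $W\subset V$ be a subspace of codimension at most $d-1$, and let $N\subset H^0(C,2K_C)$ be a subspace with $\dim N<g-d$. Suppose that $A\colon W\to V$ is linear and that
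\[q(w,w')=A(w)w'-A(w')w\]
lies in $N$ for all $w,w'\in W$. Then $A$ is a scalar multiple of the inclusion.
\end{lemma}

\begin{proof}
Suppose first that $q\neq0$. Choose $w$ so that $q(w,\cdot)$ has maximal rank, and let $w'$ lie in its kernel. Then $w'=hw$ and $A(w')=hA(w)$ for a rational function $h$ on $C$.

Given $v\in W$, the kernel of $q(w+tv,\cdot)$ has constant dimension for small $t$. So it contains a holomorphic path $w'(t)$ with $w'(0)=w'$. Differentiating at $t=0$ gives
\[q(w,\dot w')=-q(v,w')=h\cdot q(w,v).\]
Thus multiplication by $h$ preserves the nonzero finite-dimensional space $q(w,W)$. It has an eigenvector there, so $h$ is constant. The kernel of $q(w,\cdot)$ is therefore $\C w$. This gives $\dim N\geq\dim W-1\geq g-d$, a contradiction.

Hence $q=0$, and the rational function $\rho=A(w)/w$ is independent of $w\neq0$. Suppose that $\rho$ is nonconstant. Its polar divisor has degree greater than $d$, so it contains an effective divisor $Z$ of degree $d$. Every $w\in W$ vanishes on $Z$, because $\rho w$ is holomorphic. So $h^0(K_C-Z)\geq g-d+1$, and Riemann--Roch gives $h^0(Z)\geq2$. This contradicts the assumption on the gonality.
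\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:codim}]
The locus of curves of gonality at most $d$ is closed and has dimension at most $2g+2d-5$. Also $g-d\geq g-2d+2$. So the last assertion follows from the first.

To prove the first, suppose that $\codim Y<g-d$ and that the general curve in $Y$ has gonality greater than $d$. Curves with nontrivial automorphisms form a locus of codimension $g-2$, so the general curve in $Y$ has none.

\para{The family}
Choose a point $C\in Y$ that is generic over a countable field of definition of $Y$. Let $f\colon\Gamma\to\Jac(C)$ be a nonconstant map from a smooth connected projective curve, and let $\pi\colon\Gamma\to\PP^1$ be a finite map of degree at most $d$. The pair $(\Gamma,f)$ spreads out over a variety dominating $Y$, which is smooth over $Y$ at the given point. Taking a local section, we obtain a polydisc $B\subset Y$ centered at $C$, a smooth family $\mathcal{G}\to B$ with central fiber $\Gamma$, and a holomorphic map $\mathcal{G}\to\cJ_B$ over $B$ extending $f$.

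Let $V=H^0(C,K_C)$, and let $T^*$ be the cotangent space of $B$ at $C$. The restriction map $\mu\colon H^0(C,2K_C)\to T^*$ has a kernel $N$ of dimension $\codim Y$.

Choose a homology marking. Let $\omega_1,\dots,\omega_g$ be the normalized basis of $V$, and let $\tau$ be the period matrix on $B$, so that
\[\cJ_B=(B\times\C^g)/(\Z^g+\tau\Z^g).\]
The codifferential of the period map is multiplication of differentials. After rescaling $\mu$ by a nonzero constant, we therefore have $d\tau_{\alpha\beta}=\mu(\omega_\alpha\omega_\beta)$ at $C$. We use the basis $\omega_\alpha$ to identify $V$ with $\C^g$.

\para{Adjoint forms}
Cover $\PP^1$ by discs $O_r$ so small that each $\pi^{-1}(O_r)$ is a disjoint union of discs. Near $\pi^{-1}(O_r)$, lift the map $\mathcal{G}\to\cJ_B$ to a map $X^r$ with values in $\C^g$. On overlaps we have
\[X^s-X^r=p^{rs}+\tau n^{rs},\]
where $p^{rs}$ and $n^{rs}$ are locally constant integer vectors. For $w=\sum w_\alpha\omega_\alpha$, put $X^r_w=\sum w_\alpha X^r_\alpha$. The restriction of $dX^r_w$ to $\Gamma$ is the global $1$-form $u(w)=f^*w$.

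Let $d_B$ denote differentiation in the directions of $B$ along $\Gamma$, with respect to a local trivialization of $\mathcal{G}$. Define
\[\Theta^r(w,w')=u(w)\otimes d_BX^r_{w'}-u(w')\otimes d_BX^r_w.\]
A change of trivialization adds to each $d_BX^r_w$ the contraction of $u(w)$ with a fixed $T^*$-valued vector field. The two resulting terms cancel. So $\Theta^r$ is a well-defined holomorphic $1$-form on $\pi^{-1}(O_r)$ with values in the vector space $\mathcal{E}=\Hom(\bigwedge^2V,T^*)$.

Define a linear map $Q\colon\End(V)\to\mathcal{E}$ by
\[Q(A)(w,w')=\mu\big(A(w)w'-A(w')w\big).\]
By Lemma~\ref{lem:scalar} with $W=V$, the kernel of $Q$ consists of the scalars. Since $d_BX^s_w-d_BX^r_w=\mu(w\,n^{rs})$, we have
\begin{equation}\label{eq:jump}
\Theta^s-\Theta^r=Q(u\otimes n^{rs}),
\end{equation}
where $u\otimes n$ is the $\End(V)$-valued $1$-form $w\mapsto u(w)\,n$.

\para{Taking traces}
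Let $\Tr\colon\pi_*K_\Gamma\to K_{\PP^1}$ be the trace map. By \eqref{eq:jump}, the forms $\Tr\Theta^r$ glue to a holomorphic $1$-form on $\PP^1$ with values in $\mathcal{E}/Q(\End V)$. Such a form is zero. Hence
\[\Tr\Theta^r=Q(A^r)\]
for some holomorphic $\End(V)$-valued $1$-forms $A^r$ on $O_r$.

Let $\cW$ be the kernel of $u\colon V\otimes\cO_{\PP^1}\to\pi_*K_\Gamma$. It is a subbundle, because $\pi_*K_\Gamma$ is torsion-free. The forms $\Tr u(w)$ are holomorphic on $\PP^1$, so the image of $u$ lies in the kernel of $\Tr$, which has rank at most $d-1$. Thus $\cW$ has corank at most $d-1$; in particular $\cW\neq0$.

If $w$ and $w'$ are local sections of $\cW$, then $\Theta^r(w,w')=0$, and so $Q(A^r)(w,w')=0$. By Lemma~\ref{lem:scalar}, the form $A^r$ acts as a scalar on every fiber of $\cW$. This scalar is a holomorphic $1$-form on $O_r$. Subtracting it from $A^r$, we may assume that $A^r$ kills $\cW$.

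Now $A^s-A^r-\Tr(u\otimes n^{rs})$ lies in the kernel of $Q$, so it is scalar. It also kills $\cW$, so it is zero. The trace of the endomorphism $u\otimes n$ is $u(n)$. We conclude that the cocycle $\Tr u(n^{rs})$ is trivial in $H^1(\PP^1,K_{\PP^1})$. Since $\Tr$ induces an isomorphism on $H^1$, the cocycle $u(n^{rs})$ is trivial in $H^1(\Gamma,K_\Gamma)$.

On the other hand, $n^{rs}=(\Imag\tau)^{-1}\Imag(X^s-X^r)$. So $u(n^{rs})$ is the coboundary of the smooth $(1,0)$-forms
\[\eta^r=\sum_{\alpha,\beta}\big((\Imag\tau)^{-1}\big)_{\alpha\beta}\,\Imag(X^r_\alpha)\,dX^r_\beta.\]
Its Dolbeault representative $\bar\partial\eta^r$ is, up to sign, the pullback by $f$ of the flat K\"ahler form of $\Jac(C)$. The integral of this form over $\Gamma$ is nonzero, because $f$ is nonconstant. This contradiction proves the theorem.
\end{proof}

\section{Points of low degree}\label{sec:proof}

We now prove Theorem~\ref{thm:main}. Fix $d\geq2$ and $g\geq3d-1$, an extension $F/k$ of degree $d$, and a point $x\in J(F)$. Let $\widetilde F$ be a Galois closure of $F$, with group $\mathfrak{G}$. The $d$ embeddings of $F$ give points $x_1,\dots,x_d\in J(\widetilde F)$, which are permuted by $\mathfrak{G}$. Their sum lies in $J(k)$, so by \eqref{eq:franchetta}
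\begin{equation}\label{eq:sum}
x_1+\dots+x_d=0.
\end{equation}
Most of the work is to show that $x$ is torsion.

\subsection{The square of a multisection}

Let $\M_g^\circ$ be the smooth variety of curves without automorphisms. The unordered tuple $\{x_1,\dots,x_d\}$ is a rational section $\sigma$ of the relative symmetric product $\Sym^d(\cJ/\M_g^\circ)$. Let $U\subset\M_g^\circ$ be the open set on which $\sigma$ is a morphism.

\begin{proposition}\label{prop:regular}
The complement of $U$ in $\M_g$ has codimension at least $d+1$. Consequently, for every local system $\mathbb{V}$ of $\Q$-vector spaces, the restriction $H^i(\M_g;\mathbb{V})\to H^i(U;\mathbb{V})$ is an isomorphism for $i\leq 2d$.
\end{proposition}

\begin{proof}
The complement of $\M_g^\circ$ has codimension $g-2\geq d+1$. Resolve $\sigma$ by a sequence of blowups with smooth centers. The fiber over each point $C\in\M_g^\circ$ is connected by chains of rational curves. If $C\notin U$, then by Zariski's main theorem this fiber is not contracted to a point by the resolved map. So there is a nonconstant map $\gamma\colon\PP^1\to\Sym^d\Jac(C)$.

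Some component of the curve $\{(t,y):y\in\gamma(t)\}$ maps nonconstantly to $\Jac(C)$, and it has degree at most $d$ over $\PP^1$. By Theorem~\ref{thm:codim}, every component of $\M_g^\circ\setminus U$ has codimension at least $g-2d+2\geq d+1$. The last assertion follows because $\M_g$ is a smooth stack.
\end{proof}

Let $\Ut$ be the normalization of $U$ in $\widetilde F$. The preimage of $\sigma(U)$ in the fiber power $\cJ_U^d$ is finite over $U$, so the $x_i$ extend to sections over all of $\Ut$. Since $U=\Ut/\mathfrak{G}$, pullback identifies $H^*(U;\mathbb{V})$ with the $\mathfrak{G}$-invariant part of $H^*(\Ut;\mathbb{V})$. The same holds for the cohomology of $\cC_U^2$. Therefore the invariant class
\begin{equation}\label{eq:Psi}
\Psi=\sum_{i=1}^dD(x_i)_1\,D(x_i)_2
\end{equation}
descends to $H^4(\cC_U^2)$.

The class $\Psi$ is algebraic, as we see by pulling it back over a resolution of $\Ut$ and pushing forward again. It is fixed by $\delta_*$ in each factor. By Proposition~\ref{prop:taut},
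\begin{equation}\label{eq:ab}
\Psi=a\Phi+b\kappa_1\delta\qquad\text{for some }a,b\in\Q.
\end{equation}

\begin{proposition}\label{prop:vanish}
We have $a=b=0$.
\end{proposition}

\begin{proof}
\emph{Case I: $g\geq2d+2$.} Consider the ring $H^*(\Ut;\Sym H\otimes\Sym H)$. Let $\nu_i'$ and $\nu_i''$ be the copies of $\nu(x_i)$ coming from the first and second tensor factors. Taking symbols in \eqref{eq:Psi} and \eqref{eq:ab} gives
\[a\varphi+b\kappa_1\theta=\sum_{i=1}^d\nu_i'\nu_i''.\]
The classes $\nu_i'$ have degree $1$, so they anticommute. By \eqref{eq:sum} they span a space of dimension at most $d-1$. So any product of $d$ of them is zero, and $(a\varphi+b\kappa_1\theta)^d$ vanishes on $\Ut$. It therefore vanishes on $U$, and on $\M_g$ by Proposition~\ref{prop:regular}. Now apply Theorem~\ref{thm:power}.

\medskip
\emph{Case II: $g<2d+2$.} Since $g\geq3d-1$ and $d\geq2$, we have $d=2$ and $g=5$. By \eqref{eq:sum}, $\Psi=2D_1D_2$ with $D=D(x_1)$. Over $\Ut$ we thus have
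\[\int\Psi^2=4\Big(\int D^2\Big)^2=\Big(\int\Delta\Psi\Big)^2.\]
Substitute \eqref{eq:ab} in the outer terms. By Proposition~\ref{prop:regular}, the resulting identity holds in $H^4(\M_5)$. Put $h=\frac98a+10b$. Proposition~\ref{prop:products} with $\eps=8$ gives $\int\Delta\Psi=-h\kappa_1$ and
\begin{align*}
\int\Psi^2&=a^2\Big(\frac{\kappa_1^2}{64}-\frac54\kappa_2\Big)-\frac94ab\,\kappa_1^2-10b^2\kappa_1^2\\
&=a^2\Big(\frac{91}{640}\kappa_1^2-\frac54\kappa_2\Big)-\frac{h^2}{10}\kappa_1^2.
\end{align*}
The identity therefore reads
\[a^2\Big(\frac{91}{640}\kappa_1^2-\frac54\kappa_2\Big)=\frac{11}{10}h^2\kappa_1^2.\]
Multiplying by $\kappa_1$ and applying \eqref{eq:faber5}, we get $\frac{319}{20}a^2=\frac{1584}{5}h^2$, that is,
\[29\,a^2=576\,h^2.\]
Since $a$ and $h$ are rational and $29$ is not a square, $a=h=0$. Hence $b=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We first show that $x$ is torsion. Proposition~\ref{prop:vanish} gives $\Psi=0$, and so
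\begin{equation}\label{eq:height}
\sum_{i=1}^d\int D(x_i)^2=\int\Delta\Psi=0\qquad\text{in }H^2(\Ut).
\end{equation}
Suppose that $x$ has infinite order. The points of $U$ over which $x_1$ takes a torsion value then form a countable union of proper closed subsets.

The complement of $U$ in the Satake compactification of $\M_g$ has codimension at least $2$. A very general complete intersection curve $T$ in this compactification therefore lies in $U$, and it is contained in none of these closed subsets. By the Lefschetz theorem for quasiprojective varieties \cite{GM}, the map $\pi_1(T)\to\pi_1(U)$ is onto. So the monodromy group over $T$ is $\Sp_{2g}(\Z)$.

Let $T'$ be the normalization of a component of the preimage of $T$ in $\Ut$, and consider the smooth projective surface $X=\cC_{T'}$. Each $D(x_i)$ restricts to the class of a $\Q$-divisor on $X$ of degree zero on the fibers. By the Hodge index theorem its self-intersection is at most $0$, with equality only if it is numerically a multiple of a fiber. By \eqref{eq:height}, equality holds for every $i$. So a positive multiple of $x_1|_{T'}$ is represented by a line bundle in $\Pic^0(X)$.

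The monodromy group over $T'$ has finite index in $\Sp_{2g}(\Z)$, so it has no invariants in $H$. Therefore $H^1(X)=H^1(T')$, and $\Pic^0(X)$ is pulled back from $T'$. It follows that $x_1|_{T'}$ is torsion, contrary to the choice of $T$. We have shown that every element of $J(F)$ is torsion.

Finally, let $L\in\Pic(F)$ have degree $e$. Then $\eps L-eK$ lies in $J(F)$, so it is torsion. If $L'$ is any Galois conjugate of $L$, it follows that $L-L'$ is a torsion point of $J$. This point has at most $d^2$ conjugates.

The Galois group of $k$ acts on the $M$-torsion of $J$ through the full group $\Sp_{2g}(\Z/M)$, which is transitive on the points of exact order $M$. A nonzero torsion point thus has at least $2^{2g}-1>d^2$ conjugates. Hence $L=L'$ for every conjugate $L'$, and $L\in\Pic(k)$. By \eqref{eq:franchetta}, $L$ is a multiple of $K$. \qed

\end{document}
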